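\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Pb}{\mathbb P}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\Psf}{\mathsf P}
\newcommand{\Gsf}{\mathsf G}
\newcommand{\dist}{\mathrm d}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[A closedness theorem for hyperconvex representations]{A closedness theorem for hyperconvex representations of three-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Canary, Zhang and Zimmer proved that strongly irreducible hyperconvex representations of uniform lattices of $\PSL(2,\C)$ into $\PSL(d,\C)$ are rigid. We show that their real analogues in $\SL(2d,\R)$ behave instead like Hitchin representations. They are Anosov, they form an open set, and this set contains each of its Zariski dense limit points. Hence, for every closed hyperbolic three-manifold and every $d\ge2$, the Zariski dense hyperconvex representations form a union of connected components of the space of Zariski dense representations. These components are non-empty when the manifold contains two disjoint totally geodesic surfaces.
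\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the deformations in $\SL(2d,\R)$ of a uniform lattice $\Gamma\subset\SL(2,\C)$. Fix $d\ge2$, and write $V=\R^{2d}$ and $S^2=\partial\Hb^3$. We call a representation $\rho:\Gamma\to\SL(V)$ \emph{hyperconvex} if there is a continuous $\rho$-equivariant map $\xi:S^2\to\Gr_2(V)$ such that
\[\xi(x_1)\oplus\dots\oplus\xi(x_d)=V\]
whenever $x_1,\dots,x_d$ are distinct. The basic example is the restriction to $\Gamma$ of the irreducible representation
\[\tau_d:\SL(2,\C)\to\SL(d,\C)\subset\SL(2d,\R),\]
for which $\xi$ is the Veronese curve.

Hyperconvexity over $\C$ was studied by Pozzetti--Sambarino--Wienhard \cite{PSW} and Farre--Pozzetti--Viaggi \cite{FPV}. Canary--Zhang--Zimmer \cite{CZZ} showed that in that setting the strongly irreducible hyperconvex representations of a uniform lattice all extend to the ambient group, so there is nothing to deform. For surface groups the picture is the opposite. By Labourie \cite{Lab} and Guichard \cite{Gui}, the representations with a hyperconvex curve of lines make up the Hitchin components. We show that this second picture reappears in dimension three once the planes $\xi(x)$ are no longer required to be complex lines.

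Let $\Gsf^0$ be the Zariski identity component of the real Zariski closure of $\rho(\Gamma)$. Adapting a term of Nakamoto--Omoda \cite{NO}, we call $\rho$ \emph{thick} if, for $j=2$ and $j=4$, every subspace of dimension $j$ can be moved by $\Gsf^0$ to be transverse to any given subspace of codimension $j$. Zariski dense representations are thick. So is every representation whose Zariski closure contains a conjugate of $\tau_d(\SL(2,\C))$ (Lemma \ref{thick}).

\begin{theorem}\label{main}
Let $\Gamma\subset\SL(2,\C)$ be a uniform lattice and let $d\ge2$.
\begin{enumerate}
\item A hyperconvex representation $\Gamma\to\SL(2d,\R)$ is $\Psf_{2k}$-Anosov for $k=1,\dots,d-1$. The map $\xi$ is its limit map in $\Gr_2(V)$, and $\xi(S^2)$ is a Lipschitz sphere.
\item The hyperconvex representations form an open subset of $\Hom(\Gamma,\SL(2d,\R))$.
\item If a thick representation is a limit of hyperconvex representations, then it is hyperconvex.
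\end{enumerate}
\end{theorem}

The following is an immediate consequence.

\begin{corollary}\label{components}
The thick hyperconvex representations form a union of connected components of the space of thick representations, and likewise with ``Zariski dense'' in place of ``thick''. In particular, a path which starts at $\tau_d|_\Gamma$ and is Zariski dense at all later times consists of Anosov representations. These have finite kernel and discrete image.
\end{corollary}

In contrast with the complex case, such paths often exist.

\begin{theorem}\label{bending}
Suppose that $\Gamma\backslash\Hb^3$ is a manifold containing $r\ge1$ disjoint, closed, embedded, two-sided totally geodesic surfaces. Then every member of the bending family $(\rho_w)_{w\in\C^r}$ of Section \ref{sec:bending} is hyperconvex. If $r\ge2$, then this family contains Zariski dense representations into $\SL(2d,\R)$.
\end{theorem}

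We have not been able to remove the thickness hypothesis from Theorem \ref{main}(3). Thus, for general $\Gamma$ and $d\ge3$, we do not prove that the whole component of $\tau_d|_\Gamma$ in $\Hom(\Gamma,\SL(2d,\R))$ is hyperconvex. For some lattices thickness is automatic, and one does obtain whole components.

\begin{corollary}\label{whole}
Suppose that the image of $\Gamma$ in $\PSL(2,\C)$ contains an icosahedral group and a Fuchsian $(2,3,7)$-triangle group. Then the component of $\tau_4|_\Gamma$ in $\Hom(\Gamma,\SL(8,\R))$ consists of hyperconvex representations. For some such $\Gamma$ it contains Zariski dense representations.
\end{corollary}

\subsection*{The context}
Wienhard \cite[\S14]{Wie} proposed looking for analogues of Hitchin components for manifolds of dimension at least three. The published families with Zariski dense image in a simple group that we know of are of two kinds. The first consists of holonomies of convex projective structures, whose closedness is due to Benoist \cite{Ben}. The second consists of $\Hb^{p,q}$-convex cocompact representations, treated by Barbot \cite{Bar} and Beyrer--Kassel \cite{BK}. In both cases the group acts cocompactly on a manifold of its own dimension, found inside a projective space, and the proofs exploit this.

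The first two values of $d$ meet these families. Since $\SL(4,\R)$ is locally isomorphic to $\mathsf{SO}(3,3)$, the case $d=2$ of Theorem \ref{main} is contained in \cite{BK}, where no thickness is needed. For $d=3$, the second exterior power of the holonomy of a strictly convex projective structure is hyperconvex. Here $\xi(x)$ is the pencil of lines tangent to the convex domain at $x$, and the point is that a strictly convex $C^1$ plane curve has no three concurrent tangents. For general $d$ no invariant three-manifold is evident, and we argue differently.

\subsection*{Outline of proofs}
We regard each $f\in V^*$ as a section of the plane bundle $\xi^*$ over $S^2$. Hyperconvexity forces these sections to behave like complex polynomials of degree $d-1$: all their zeros have positive index. Counting the zeros in a disc, as in Sturm theory, gives nested cones in $V^*$, and the Anosov property follows. Openness comes from following clusters of zeros through successive scales.

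For closedness, we divide $V$ by $d-2$ of the planes $\xi(y)$, in the spirit of the tangent projections of \cite{FPV}. We then assign to each $m\in\Hb^3$ a barycenter $p_m$ of the projected sphere. Given $x,x'\in S^2$, a winding number argument produces a continuum in $\overline{\Hb^3}$ from $x$ to $x'$ whose barycenters lie on a geodesic of $\Hb^{3,2}$. If the projections of $\xi(x)$ and $\xi(x')$ are nearly non-transverse, this continuum stays close to $S^2$. An area estimate, for which thickness is needed, shows that it has few points at each scale. So it is short, and $x$ is close to $x'$.

\section{Background}

We use the ball model of $\Hb^3$, with origin $o$ and hyperbolic distance $\dist$. The Euclidean distance on the closed ball is $|x-y|$. We give $V$, $V^*$ and their exterior powers the standard Euclidean norms. The notation $a\lesssim b$ means $a\le Cb$ for a constant $C$, and $a\asymp b$ means $a\lesssim b\lesssim a$.

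\subsection{Anosov representations}
Let $\sigma_1\ge\dots\ge\sigma_{2d}$ denote singular values. By \cite{KLP,BPS}, a representation $\rho:\Gamma\to\SL(V)$ is \emph{$\Psf_k$-Anosov} if and only if there are $c,C>0$ such that
\[\log\frac{\sigma_k(\rho(\gamma))}{\sigma_{k+1}(\rho(\gamma))}\ge c\,\dist(o,\gamma o)-C\qquad\text{for all }\gamma\in\Gamma.\]
We use the following standard facts \cite{GW,BPS}.
\begin{enumerate}
\item[(A1)] A $\Psf_k$-Anosov representation has a continuous equivariant limit map $\xi^k:S^2\to\Gr_k(V)$. It sends the attracting fixed point of an infinite order element $\gamma$ to the attracting $k$-plane of $\rho(\gamma)$.
\item[(A2)] Suppose $k\le d$, $\gamma_io\to y$ and $\gamma_i^{-1}o\to y^-$. Then every limit of $\wedge^k\rho(\gamma_i)/\|\wedge^k\rho(\gamma_i)\|$ has image $\wedge^k\xi^k(y)$, and it annihilates $\wedge^k\xi^k(y')$ exactly when $y'=y^-$.
\item[(A3)] The $\Psf_k$-Anosov representations form an open set, on which $\xi^k$ varies continuously in the uniform topology.
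\end{enumerate}

\subsection{Equivariant norms}
Fix a continuous, compactly supported function $\chi:\Hb^3\to[0,1]$ such that the $\Gamma$-translates of $\chi^{-1}(1)$ cover $\Hb^3$. Given $\rho$, set
\[\|v\|_m^2=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}m)\,\|\rho(\gamma)^{-1}v\|^2\qquad(m\in\Hb^3,\ v\in V).\]
We use the same notation for the induced norms on $V^*$ and on exterior powers. These norms are equivariant and depend continuously on $m$. Moreover
\begin{equation}\label{lip}
\|\cdot\|_o\asymp\|\cdot\|\qquad\text{and}\qquad\|\cdot\|_{m'}\lesssim e^{L\dist(m,m')}\|\cdot\|_m,
\end{equation}
where $L$ and the implied constants are uniform when $\rho$ stays in a compact set.

\subsection{Thick representations}
The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{thick}
If the Zariski closure of $\rho(\Gamma)$ contains a conjugate of $\tau_d(\SL(2,\C))$, then $\rho$ is thick.
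\end{lemma}

\section{Zeros of sections}

In this section we prove Theorem \ref{main}(1). Let $\rho$ be hyperconvex, and write $\xi(E)=\sum_{x\in E}\xi(x)$ for a finite set $E\subset S^2$. Restriction makes each $f\in V^*$ a section of the orientable plane bundle $\xi^*$. By hyperconvexity, a non-zero $f$ has at most $d-1$ zeros, and the values of $f$ at any $d$ points can be prescribed freely.

\subsection{The divisor of a section}
The extraction of roots in the next proof is an old device from the theory of continuous maps of the plane \cite{RR}.

\begin{lemma}\label{zeros}
For one of the two orientations of $\xi$, every zero of every non-zero $f\in V^*$ has positive index, and the indices of $f$ add up to $d-1$. The sections with $d-1$ distinct zeros are dense in $V^*$.
\end{lemma}

\begin{proof}
Let $x$ be a zero of $f\ne0$. Choose $u_1,u_2\in V^*$ which vanish at the other zeros of $f$ and form a basis of $\xi(x)^*$. Near $x$ write $f=a_1u_1+a_2u_2$, with $a=(a_1,a_2)$ a continuous map to $\R^2=\C$. For $c\in\R^2$, the section $f_c=f-c_1u_1-c_2u_2$ is non-zero. It vanishes at the other zeros of $f$ and on $a^{-1}(c)$.

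Suppose first that $f$ has $d-1$ zeros. Then $a$ is injective, since otherwise some $f_c$ would have $d$ zeros. So the index at $x$ is $\pm1$. The pairs formed by such an $f$ and an ordering of its zeros make up a connected space, so the sign is always the same. Orient $\xi$ so that it is $+1$. Then $\xi^*$ has Euler number $d-1$.

Now let $f$ be arbitrary, and suppose that the index $i$ at $x$ satisfies $|i|\ge2$. On a small disc we can write $a=b^{|i|}$, where $b$ is continuous and has index $\pm1$. The image of $b$ contains a neighborhood of $0$, so every small $c\ne0$ has at least two preimages under $a$. Thus $f_c$ has more zeros than $f$, and has a zero near each zero of $f$.

After finitely many such steps we reach a section $f'$, arbitrarily close to $f$, which has a zero near each zero of $f$ and whose indices lie in $\{-1,0,1\}$. It has at most $d-1$ zeros and their indices add up to $d-1$. So it has exactly $d-1$ zeros, each of index $1$. The index of a zero of $f$ is the number of nearby zeros of $f'$, which is positive.
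\end{proof}

Let $\hat\xi(y)\in\wedge^2V$ be the positively oriented unit bivector of $\xi(y)$. Since $\Gamma$ preserves the orientation of $S^2$, the lemma shows that $\rho(\gamma)\hat\xi(y)$ is a positive multiple of $\hat\xi(\gamma y)$.

Let $Z(f)$ be the set of zeros of $f$, counted with their indices. By the lemma, $Z$ is a \emph{divisor map} for $\rho$. By this we mean a continuous equivariant map
\[Z:\Pb(V^*)\to\Sym^{d-1}(S^2)\]
with the following property: for each set $E$ of $k\le d-1$ points, there is a subspace of codimension $2k$ in $V^*$ on which $Z(f)$ contains $E$.

\subsection{The Anosov property}
The next proof is a version of the cone criterion for domination; compare Bochi--Gourmelon \cite{BG}.

\begin{proposition}\label{anosov}
A representation with a divisor map is $\Psf_{2k}$-Anosov for $k=1,\dots,d-1$. If it is hyperconvex, then $\xi$ is its limit map in $\Gr_2(V)$.
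\end{proposition}

\begin{proof}
Fix $k$, and let $(m_t)$ be a unit speed geodesic. Let $U_t\subset S^2$ be the closed disc of endpoints of rays from $m_t$ making an angle at most $\pi/2$ with the geodesic. Let $\mathcal C_t\subset\Pb(V^*)$ be the closed set of those $[f]$ for which $Z(f)$ has at least $k$ points in $U_t$. The disc $U_{t+1}$ lies in the interior of $U_t$. By continuity of $Z$ and cocompactness of $\Gamma$, there is a uniform $\epsilon>0$ such that $\mathcal C_t$ contains the $\epsilon$-neighborhood of $\mathcal C_{t+1}$, measured with $\|\cdot\|_{m_t}$ or with $\|\cdot\|_{m_{t+1}}$.

Fix an integer $T>0$. Prescribing $k$ points in $U_{T+1}$ gives a subspace $F$ of codimension $2k$ with $\Pb(F)\subset\mathcal C_{T+1}$. Prescribing $d-k$ points outside $U_{-1}$ gives a subspace $E$ of dimension $2k$ with $\Pb(E)\cap\mathcal C_{-1}=\emptyset$. For $0\le t\le T$, the $\epsilon$-neighborhood of $\Pb(F)$ lies in $\mathcal C_t$, while $\Pb(E)$ is at distance at least $\epsilon$ from $\mathcal C_t$.

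Take non-zero $e\in E$ and $f\in F$, and let $s_t$ be the largest $s\ge0$ with $[f+se]\in\mathcal C_t$. By the previous paragraph, $s_t\asymp\|f\|_{m_t}/\|e\|_{m_t}$. Multiplying $s_{t+1}$ by $1+\delta$ moves the point $[f+s_{t+1}e]$ by $O(\delta)$. So $s_t\ge(1+\delta)s_{t+1}$ for a uniform $\delta>0$, and
\[\frac{\|f\|_{m_T}}{\|f\|_{m_0}}\lesssim(1+\delta)^{-T}\,\frac{\|e\|_{m_T}}{\|e\|_{m_0}}.\]
Apply this to the geodesic from $o$ to $\gamma o$. The min-max formula for singular values shows that $\rho$ is $\Psf_{2k}$-Anosov.

Suppose $\rho$ is hyperconvex and $k=1$. On the axis of an element $\gamma$ with attracting point $\gamma^+$, we may take $F=\xi(\gamma^+)^\perp$ for every $T$. The inequality then shows that this invariant subspace carries the $2d-2$ smallest eigenvalues of $f\mapsto f\circ\rho(\gamma)$. So $\xi(\gamma^+)$ is the attracting plane of $\rho(\gamma)$. Attracting points are dense in $S^2$, so $\xi$ is the limit map.
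\end{proof}

\subsection{The area of the limit set}
We finish the proof of Theorem \ref{main}(1), and construct a measure which is needed for closedness. The first half of the next proof is the Gluck--Warner description of great circle fibrations of $S^3$ \cite{GlW}.

\begin{lemma}\label{lipschitz}
The set $\xi(S^2)$ is a Lipschitz surface in $\Gr_2(V)$.
\end{lemma}

\begin{proof}
Fix $y_0\in S^2$, a set $D$ of $d-2$ other points, and one further point $x'$. Let $\bar\xi(y)$ be the image of $\xi(y)$ in the four-dimensional space $V/\xi(D)$. For $y\notin D\cup\{x'\}$, this plane is the graph of a linear map $A(y):\bar\xi(y_0)\to\bar\xi(x')$. For $y\ne y'$ the determinant of $A(y)-A(y')$ is non-zero, and by connectedness we may choose bases so that it is always positive. Writing $A(y)z=a(y)z+b(y)\bar z$ for $z\in\C$, we get
\[|b(y)-b(y')|<|a(y)-a(y')|.\]
So $a$ is a chart in which $\bar\xi$ is bi-Lipschitz. It remains to show that, near $y_0$, distances between the planes $\xi(y)$ are at most a constant times the distances between the planes $\bar\xi(y)$.

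Suppose this fails along distinct points $y_i,y_i'\to y_0$. Choose a unit vector of $\xi(y_i')$ as far as possible from $\xi(y_i)$, and let $w_i$ be its normalized component orthogonal to $\xi(y_i)$. Pass to a subsequence so that $w_i\to w$ and $\xi(y_i)\oplus\xi(y_i')\to X$. Then $w\in X$ is orthogonal to $\xi(y_0)\subset X$, and $w\in\xi(y_0)+\xi(D)$. Hence $X\cap\xi(D)\ne0$, and some $f\ne0$ vanishes on $X+\xi(D)$. This $f$ is a limit of sections vanishing at $y_i$ and $y_i'$. So $Z(f)$ contains $D$ and contains $y_0$ twice, which makes $d$ points. This is a contradiction.
\end{proof}

Let $\mathcal Q\subset\Sym^2(\wedge^3V)$ be the closed convex cone of finite sums of tensors $\eta\otimes\eta$ with $\eta\in\wedge^3V$ decomposable. For a subspace $W\subset V^*$, let $\Theta\mapsto\Theta[W]$ be the linear functional with $(\eta\otimes\eta)[W]=\|\eta|_W\|^2$.

\begin{lemma}\label{area}
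There is a non-atomic $\mathcal Q$-valued measure $\Omega$ on $S^2$ with the following properties.
\begin{enumerate}
\item $2\pi\le\Omega(S^2)[V^*]\le2\pi(d-1)$.
\item $\Omega(\gamma B)=\int_B\|\rho(\gamma)\hat\xi(y)\|^{-3}\,\rho(\gamma)\,d\Omega(y)$ for every $\gamma\in\Gamma$ and every Borel set $B$.
\item Let $D$ consist of $d-2$ points and let $W=\xi(D)^\perp$. A standard Gaussian element of $W$ has a zero in $B\setminus D$ with probability at least $\frac1{2\pi}\Omega(B)[W]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in a Lipschitz chart given by Lemma \ref{lipschitz}, with a Lipschitz positive orthonormal frame $e_1,e_2$ of $\xi$. At almost every $y$ the frame is differentiable. For $f\in\xi(y)^\perp$, let $J_y(f)$ be the Jacobian at $y$ of $(f(e_1),f(e_2))$. This is a quadratic form in $f$. It is semidefinite, because its sign, when non-zero, determines the index of $f$ at $y$. Write $|J_y(f)|=\sum_if(\phi_i)^2$ with $\phi_i\in V$. Set $\eta_i=e_1\wedge e_2\wedge\phi_i$ and
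\[d\Omega(y)=\sum_i\eta_i\otimes\eta_i\;dy.\]
This is independent of the choice of the $\phi_i$ and of the chart. If the frame is replaced by one of area $\lambda$, then $J_y$ is multiplied by $\lambda$ and the expression by $\lambda^3$. This shows that $\Omega$ is well defined and satisfies (2).

Suppose that $W\to\xi(y)^*$ is onto for all $y\in B$. Apply the area formula to the Lipschitz map $(y,f)\mapsto f$, defined on the pairs with $y\in B$ and $f\in W\cap\xi(y)^\perp$. Its Jacobian is $|J_y(f)|/\|\hat\xi(y)|_W\|$. The norm of $\phi_i$ on $W\cap\xi(y)^\perp$ is $\|\eta_i|_W\|/\|\hat\xi(y)|_W\|$. We obtain the Kac--Rice formula: the expected number of zeros in $B$ of a standard Gaussian element of $W$ is
\[\frac1{2\pi}\int_B\frac{\sum_i\|\eta_i|_W\|^2}{\|\hat\xi(y)|_W\|^3}\,dy.\]
Taking $W=V^*$ gives (1). For (3), note that the denominator is at most $1$, and that a non-zero element of $\xi(D)^\perp$ has at most one zero outside $D$.
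\end{proof}

\section{Openness}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $\rho$ be hyperconvex, with divisor map $Z$. By Proposition \ref{anosov} and (A3), every $\rho'$ near $\rho$ is $\Psf_2$-Anosov, and its limit map $\xi'$ is uniformly close to $\xi$. We prove the following by induction on $j$.

\medskip
\noindent\textbf{Claim:} For every $\delta>0$, the following holds for all $\rho'$ close enough to $\rho$. If $S$ is a set of $j$ points and $f\ne0$ vanishes on $\xi'(x)$ for all $x\in S$, then $Z(f)$ has at least $j$ points within $\delta$ of $S$.
\medskip

Since $Z(f)$ has only $d-1$ points, the case $j=d$ says that $\rho'$ is hyperconvex.

The case $j=1$ follows from the uniform continuity of $Z$, so let $j\ge2$. As $\Gamma$ is cocompact, there are $r>0$ and a finite set $\Phi\subset\Gamma$ such that each $x\in S^2$ has some $g\in\Phi$ for which $g^{-1}$ is $\frac12$-Lipschitz on the ball $B(gx,r)$. Let $K\ge1$ be a Lipschitz constant for all elements of $\Phi$. We may assume $\delta\le r$, and we put $\eta=\delta/2K$. Take $\rho'$ so close to $\rho$ that:
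\begin{itemize}
\item the claim holds for sets of fewer than $j$ points, with $\eta/3j$ in place of $\delta$;
\item for all $g\in\Phi$ and $f\ne0$, the points of $Z(f)$ and of $Z(\rho(g)^{-1}\rho'(g)f)$ can be matched within distance $\delta/2$.
\end{itemize}

If $\diam S\ge\eta$, then $S$ splits into two non-empty parts at distance at least $\eta/j$. Applying the first condition to each part, we find $j$ points of $Z(f)$ within $\eta/3j$ of $S$.

If $\diam S<\eta$, we show that $Z(f)$ has $j$ points within $\delta$ of any given $x\in S$. We use a second induction, on $\lceil\log_2(\eta/\diam S)\rceil$. Choose $g\in\Phi$ for $x$. Then $\rho'(g)f$ vanishes on $\xi'(gS)$, and
\[2\diam S\le\diam gS<\delta/2.\]
By the previous paragraph or by the second induction, $Z(\rho'(g)f)$ has $j$ points within $\delta$ of $gx$. So $Z(\rho(g)^{-1}\rho'(g)f)=g^{-1}Z(\rho'(g)f)$ has $j$ points within $\delta/2$ of $x$. The second condition finishes the proof.
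\end{proof}

\section{Closedness}

In this section we prove Theorem \ref{main}(3). Let $\rho_n\to\rho$, where $\rho$ is thick and each $\rho_n$ is hyperconvex. Let $\xi_n$, $Z_n$ and $\Omega_n$ be the objects attached to $\rho_n$ above. Thickness enters only through the following lemma.

\begin{lemma}\label{uniform}
After passing to a subsequence, the following hold.
\begin{enumerate}
\item There are $c>0$ and a finite set $Y\subset S^2$ with this property. For all $n$ and any two decomposable unit bivectors $P,P'\in\wedge^2V^*$, some $y\in Y$ satisfies both $|P(\hat\xi_n(y))|\ge c$ and $|P'(\hat\xi_n(y))|\ge c$.
\item For each $r>0$ there is $c(r)>0$ such that $\Omega_n(B)[W]\ge c(r)$ for all large $n$, all balls $B\subset S^2$ of radius $r$ and all $W\in\Gr_4(V^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $x_0\in S^2$ and assume that $\hat\xi_n(x_0)\to N$. By thickness, the conditions $P(gN)\ne0$ and $P'(gN)\ne0$ define non-empty Zariski open subsets of the irreducible variety $\Gsf^0$. So both hold for some $g=\rho(\gamma)$. By compactness, finitely many $\gamma$ suffice for all pairs $P,P'$, with a uniform lower bound. Take $Y$ to be the set of the corresponding points $\gamma x_0$, and discard finitely many $n$.

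(2) If this fails, then along a subsequence there are an open ball $B$ and subspaces $W_n\to W$ with $\Omega_n(B)[W_n]\to0$. By Lemma \ref{area}(1), we may assume that $\Omega_n$ converges weakly to a non-zero $\mathcal Q$-valued measure $\Omega$. By Lemma \ref{area}(2),
\[\Omega(\gamma^{-1}B)[\rho(\gamma)^{-1}W]=0\qquad\text{for all }\gamma\in\Gamma.\]
Consider the density of $\Omega$ with respect to the scalar measure $\Omega[V^*]$. At a typical point $x$ it is a non-zero element $\Theta\in\mathcal Q$, and $\Theta[\rho(\gamma)^{-1}W]=0$ whenever $\gamma x\in B$. Choose one non-zero summand $\eta\otimes\eta$ of $\Theta$, and let $A\subset V$ be the three-plane of $\eta$. Then
\[\rho(\gamma)A\cap W^\perp\ne0\qquad\text{for all }\gamma\in\Gamma_B:=\{\gamma:\gamma x\in B\}.\]
Finitely many translates of $B$ cover $S^2$, so finitely many left translates of $\Gamma_B$ cover $\Gamma$. Hence the Zariski closure of $\rho(\Gamma_B)$ contains a coset $\Gsf^0g_0$. So no element of $\Gsf^0$ moves $g_0A$ off the codimension four subspace $W^\perp$. This contradicts thickness.
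\end{proof}

For a set $E$ of at most $d$ points, put
\[\Delta_n(E)=\Big\|\bigwedge_{y\in E}\hat\xi_n(y)\Big\|\in(0,1].\]
We write $E+x$ for $E\cup\{x\}$. The main step is the following estimate.

\begin{proposition}\label{key}
There are $c,\beta>0$ such that, for all large $n$, all sets $D$ of $d-2$ points and all distinct $x,x'\notin D$,
\begin{equation}\label{keyineq}
\Delta_n(D+x+x')\,\Delta_n(D)\ge c\,|x-x'|^\beta\,\Delta_n(D+x)\,\Delta_n(D+x').
\end{equation}
\end{proposition}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{main}(3)]
Inequality \eqref{keyineq} also holds when $|D|<d-2$, with a smaller constant. Indeed, apply Lemma \ref{uniform}(1) to a plane in $\xi_n(D+x)^\perp$ and a plane in $\xi_n(D+x')^\perp$. It gives a point $y\notin D+x+x'$ with
\[\Delta_n(D+y+x)\gtrsim\Delta_n(D+x)\qquad\text{and}\qquad\Delta_n(D+y+x')\gtrsim\Delta_n(D+x').\]
Adding a point never increases $\Delta_n$. So the inequality for $D+y$ implies the one for $D$, and we conclude by descending induction on $|D|$.

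Let $E=\{x_1,\dots,x_k\}$ and $E'=\{x_1',\dots,x'_{d-k}\}$ be at distance at least $\epsilon$. Multiply the inequalities \eqref{keyineq} for $x=x_i$, $x'=x_j'$ and $D=\{x_1,\dots,x_{i-1},x_1',\dots,x'_{j-1}\}$, over all $i$ and $j$. The product telescopes to
\[\Delta_n(E\cup E')\ge c(\epsilon)\,\Delta_n(E)\,\Delta_n(E').\]
Thus $\xi_n(E)$ and $\xi_n(E')$ are complementary subspaces which are transverse uniformly in $n$, $E$ and $E'$.

We claim that the maps $Z_n$ are equicontinuous. Otherwise, along a subsequence, there are unit vectors $f_n,f_n'\to f$ such that $Z_n(f_n)$ and $Z_n(f_n')$ have different limits. By Lemma \ref{zeros} we may assume that $f_n$ and $f_n'$ each have $d-1$ distinct zeros. Some point $x$ has multiplicity $k\ge1$ in the first limit and smaller multiplicity in the second. So $f_n$ has a set $E_n$ of $k$ zeros converging to $x$, while $f_n'$ has a set $E_n'$ of $d-k$ zeros staying away from $x$. Then $f$ vanishes on $\lim\xi_n(E_n)\oplus\lim\xi_n(E_n')=V$, which is absurd.

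So we may assume that $Z_n\to Z$ uniformly. The map $Z$ is continuous and $\rho$-equivariant, and it contains a given set $E$ on any limit of the subspaces $\xi_n(E)^\perp$. Hence it is a divisor map, and $\rho$ is $\Psf_2$-Anosov by Proposition \ref{anosov}. By (A3), the maps $\xi_n$ converge to the limit map $\xi$ of $\rho$. If $f\ne0$ vanishes on $\xi(x)$, then $f$ is a limit of sections vanishing on $\xi_n(x)$, so $x$ belongs to $Z(f)$. Therefore $f$ vanishes on at most $d-1$ of the planes $\xi(x)$, and $\rho$ is hyperconvex.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Fix $n$, $D$, $x$ and $x'$. We drop the index $n$, so that $\rho$ now denotes $\rho_n$. All implied constants are independent of $n$, $D$, $x$ and $x'$.

Let $\bar V=V/\xi(D)$ and $W=\bar V^*=\xi(D)^\perp$. Let $\bar\xi(y)\in\wedge^2\bar V$ be the image of $\hat\xi(y)$. The quotient of the standard norm gives a volume form on $\bar V$, and hence a symmetric pairing $\langle\cdot,\cdot\rangle$ on $\wedge^2\bar V$ by the wedge product. By hyperconvexity and connectedness, we may choose its sign so that
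\[\langle\bar\xi(y),\bar\xi(y')\rangle\ge0\qquad\text{for all }y,y'\in S^2.\]
We call the non-negative multiples of the bivectors $\bar\xi(y)$ \emph{positive}.

Let $N$ and $N'$ be the unit multiples of $\bar\xi(x)$ and $\bar\xi(x')$. Then
\[\kappa:=\langle N,N'\rangle=\frac{\Delta(D+x+x')\,\Delta(D)}{\Delta(D+x)\,\Delta(D+x')}.\]
We must bound $|x-x'|$ by a constant times a positive power of $\kappa$.

Let $|\cdot|_m$ be the quotient on $\bar V$ of the norm $\|\cdot\|_m$, rescaled so that it has the chosen volume form. We use the same notation on $\wedge^2\bar V$. After increasing $L$, the inequalities \eqref{lip} hold for these norms.

\medskip
\noindent\textbf{Step 1: Barycenters.}
With $Y$ as in Lemma \ref{uniform}(1), set
\[\omega_m=\sum_{\gamma\in\Gamma}\sum_{y\in Y}\chi(\gamma^{-1}m)\,\rho(\gamma)\hat\xi(y)\in\wedge^2V.\]
This is a continuous equivariant function of $m\in\Hb^3$. It has boundedly many non-zero terms, each of bounded $\|\cdot\|_m$-norm. By Lemma \ref{uniform}(1), every decomposable $P\in\wedge^2V^*$ has absolute value $\gtrsim\|P\|_m$ on one of them.

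If $M\in\wedge^2\bar V$ is decomposable, then $\langle\cdot,M\rangle$ is a decomposable element of $\wedge^2W$ of the same norm. So, after multiplication by a common positive factor, the images in $\wedge^2\bar V$ of the terms of $\omega_m$ are positive bivectors $N_i$ with
\[|N_i|_m\lesssim1\qquad\text{and}\qquad\max_i|\langle N_i,M\rangle|\gtrsim|M|_m\quad\text{for all decomposable }M.\]
Positive bivectors pair non-negatively. Hence $\langle\sum N_i,M\rangle\asymp|M|_m$ for positive $M$, and so $\langle\sum N_i,\sum N_i\rangle\asymp1$.

Let $p_m$ be the positive multiple of $\sum N_i$ with $\langle p_m,p_m\rangle=1$. Then
\begin{equation}\label{pm}
\langle p_m,M\rangle\asymp|M|_m\qquad\text{for all positive }M.
\end{equation}
Applying \eqref{pm} at another point $m'$ to the $N_i$, we find that every decomposable $M$ satisfies
\[|M|_m\lesssim\max_i|N_i|_{m'}\,|M|_{m'}\lesssim\langle p_m,p_{m'}\rangle\,|M|_{m'}.\]
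Let $s_1\ge\dots\ge s_4$ be the singular values of $|\cdot|_m$ relative to $|\cdot|_{m'}$ on $\bar V$. Their product is $1$. If $s_1s_2\le C$, then $s_2^2\ge s_3s_4\ge1/C$, and so $s_1\le C^{3/2}$. By symmetry in $m$ and $m'$, we conclude that
\begin{equation}\label{compare}
\langle p_m,p_{m'}\rangle\lesssim1\quad\Longrightarrow\quad|\cdot|_m\asymp|\cdot|_{m'}\ \text{ on }\bar V.
\end{equation}

\medskip
\noindent\textbf{Step 2: A continuum from $x$ to $x'$.}
We first check that
\begin{equation}\label{boundary}
\omega_m/\|\omega_m\|\to\hat\xi(y)\qquad\text{as }m\to y\in S^2.
\end{equation}
No uniformity in $n$ is needed here. Given $m_i\to y$, pass to a subsequence and choose $\gamma_i\in\Gamma$ with $\gamma_i^{-1}m_i\to m_0\in\Hb^3$ and $\gamma_i^{-1}o\to y^-$. Let $R$ be a limit of the normalized maps $\wedge^2\rho(\gamma_i)$.

By (A2), $R\hat\xi(y^-)=0$ and $R\hat\xi(y')\ne0$ for $y'\ne y^-$. In the second case $R\hat\xi(y')$ is a positive multiple of $\hat\xi(y)$, because $\gamma_iy'\to y$. The terms of $\omega_{m_0}$ lie over at least two points of $S^2$, since Lemma \ref{uniform}(1) forces $|Y|\ge2$. So $R\omega_{m_0}$ is a positive multiple of $\hat\xi(y)$, and \eqref{boundary} follows.

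Choose a non-zero $f\in W$ vanishing at $x$, and a basis $u_1,u_2$ of the elements of $W$ vanishing at $x'$. Define
\[\psi(m)=\big(\omega_m(f,u_1),\,\omega_m(f,u_2)\big)\in\R^2,\qquad\mathcal K=\psi^{-1}(0)\subset\Hb^3,\qquad\Sigma=D+x+x'.\]
Off $\Sigma$, the sections $u_1,u_2$ form a frame of $\xi^*$ and $f$ does not vanish. There the vector $(\hat\xi(y)(f,u_1),\hat\xi(y)(f,u_2))$ is the coordinate vector of $f$ in this frame, up to a non-zero scalar and a fixed rotation.

By \eqref{boundary}, the set $\mathcal K\cup\Sigma$ is compact, and $\psi/|\psi|$ extends continuously to its complement in the closed ball. The winding number of the extension around a point of $\Sigma$ is, up to a global sign, the index of $f$ minus the index of $u_1$. So it is $\pm1$ at $x$, $\mp1$ at $x'$, and $0$ at the points of $D$.

It follows that $x$ and $x'$ lie in the same component of $\mathcal K\cup\Sigma$. If not, they are separated in the closed ball by a compact, properly embedded, oriented surface disjoint from $\mathcal K\cup\Sigma$. The map $\psi/|\psi|$ is defined on this surface, so its total winding number along the boundary is zero. But that boundary also bounds a region of $S^2$ containing $x$ and not $x'$, so the total winding number is $\pm1$.

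\medskip
\noindent\textbf{Step 3: The barycenters of $\mathcal K$ lie on a geodesic.}
Let $\Pi,\Pi'\subset\bar V$ be the planes of $N$ and $N'$, so that $\bar V=\Pi\oplus\Pi'$. Let $w$ span $\Pi'\cap\ker f$. Write
\[p_m=\alpha N+\alpha'N'+A,\qquad A\in\Pi\wedge\Pi'.\]
The form $f$ kills $\Pi$, while $u_1,u_2$ kill $\Pi'$ and restrict to a basis of $\Pi^*$. So $m\in\mathcal K$ if and only if $A\in\Pi\wedge w$.

The space $\Pi\wedge w$ is isotropic for $\langle\cdot,\cdot\rangle$ and is orthogonal to $N$ and $N'$. Hence on $\mathcal K$ we have $2\kappa\alpha\alpha'=1$, and $\alpha,\alpha'>0$ by \eqref{pm}. Define $t=t(m)$ by $\alpha=e^t/\sqrt{2\kappa}$. For $m,m'\in\mathcal K$ we obtain
\begin{equation}\label{cosh}
\langle p_m,p_{m'}\rangle=\cosh\big(t(m)-t(m')\big).
\end{equation}
Moreover $\langle p_m,N\rangle=\sqrt{\kappa/2}\,e^{-t}$ and $\langle p_m,N'\rangle=\sqrt{\kappa/2}\,e^{t}$. By \eqref{pm} and \eqref{lip}, both quantities are $\gtrsim e^{-L\dist(o,m)}$. Therefore
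\begin{equation}\label{depth}
e^{-\dist(o,m)}\lesssim\big(\sqrt\kappa\,e^{-|t(m)|}\big)^{1/L}\qquad\text{for all }m\in\mathcal K.
\end{equation}

\medskip
\noindent\textbf{Step 4: Counting.}
For integers $j$ and $s\ge0$, let $\mathcal N_{j,s}$ be a maximal $1$-separated subset of
\[\{m\in\mathcal K:\ j\le t(m)<j+1,\ \ s\le\dist(o,m)<s+1\}.\]
We claim that $\#\mathcal N_{j,s}\lesssim1$.

For $m\in\mathcal N_{j,s}$, let $B_m\subset S^2$ be the hemisphere, as seen from $m$, which faces away from $o$. (Take any hemisphere if $m=o$.) If $y\in B_m$, then the ray from $o$ to $y$ passes within a universal distance of $m$. So each point of $S^2$ lies in boundedly many of the $B_m$. Let $\mathcal A_m$ be the set of non-zero elements of $W$ with a zero in $B_m\setminus D$. A non-zero element of $W$ has at most one zero outside $D$, so the sets $\mathcal A_m$ also have bounded overlap.

Choose $\gamma$ with $\gamma^{-1}m$ in the support of $\chi$. Then $\gamma^{-1}B_m$ contains a ball of a fixed radius. Apply Lemma \ref{area}(3) and Lemma \ref{uniform}(2) to this ball and to $\gamma^{-1}D$. By equivariance, $\mathcal A_m$ has measure $\gtrsim1$ for the Gaussian measure on $W$ defined by $|\cdot|_m$. Here we use that $\mathcal A_m$ is a cone, and that the Gaussian measures of a cone for two comparable norms are comparable.

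By \eqref{cosh} and \eqref{compare}, the norms $|\cdot|_m$ with $m\in\mathcal N_{j,s}$ are all comparable to one another. So all the $\mathcal A_m$ have measure $\gtrsim1$ for a single probability measure. Since they have bounded overlap, the claim follows.

\medskip
To finish, note that $\mathcal K$ is covered by the hyperbolic unit balls centered at the points of the sets $\mathcal N_{j,s}$. These balls have Euclidean diameter $\lesssim e^{-s}$. By Step 2, together with the finite set $\Sigma$ they cover a connected set containing $x$ and $x'$. So their diameters add up to at least $|x-x'|$. By Step 4 and \eqref{depth},
\[|x-x'|\lesssim\sum_{j\in\mathbb Z}\ \sum_{s:\ \mathcal N_{j,s}\ne\emptyset}e^{-s}\lesssim\sum_{j\in\mathbb Z}\big(\sqrt\kappa\,e^{-|j|}\big)^{1/L}\lesssim\kappa^{1/2L}.\]
This proves Proposition \ref{key} with $\beta=2L$. \qed

\section{Examples}

\subsection{Bending}\label{sec:bending}
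We use the bending construction of Johnson--Millson \cite{JM}, in a form which allows torsion. Consider a locally finite $\Gamma$-invariant family of disjoint planes in $\Hb^3$, with a $\Gamma$-invariant choice of coorientations. Let $\Pi_1,\dots,\Pi_r$ represent its orbits.

The stabilizer of $\Pi_i$ lies in a conjugate of $\SL(2,\R)$. So its image under $\tau_d$ commutes with an antilinear involution $c_i$ of $V=\C^d$, namely complex conjugation for the corresponding real structure. Given $w\in\C^r$, attach to the plane $\gamma\Pi_i$ the element
\[\tau_d(\gamma)\exp(w_ic_i)\tau_d(\gamma)^{-1}\in\SL(V).\]
Fix a point $b$ in a complementary region $\mathcal R$ of the planes, and define
\[\rho_w(\gamma)=z_1^{\pm1}\cdots z_s^{\pm1}\,\tau_d(\gamma).\]
Here $z_1,\dots,z_s$ are attached to the planes crossed, in order, from $b$ to $\gamma b$, and the signs are given by the coorientations. Then $\rho_w$ is a representation. Changing $\mathcal R$ changes it by a conjugation.

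\begin{proof}[Proof of Theorem \ref{bending}]
The proof applies to any family of planes as above. The stabilizer of a complementary region acts cocompactly on the closure of that region. Its limit set therefore contains two distinct round circles, so it is Zariski dense in the real group $\SL(2,\C)$. On the stabilizer of $\mathcal R$ we have $\rho_w=\tau_d$. By Lemma \ref{thick} every $\rho_w$ is thick. Since $\rho_0=\tau_d|_\Gamma$ and $\C^r$ is connected, Corollary \ref{components} shows that every $\rho_w$ is hyperconvex.

Now let $r\ge2$. We may assume that $\mathcal R$ is adjacent to both $\Pi_1$ and $\Pi_2$. Let $\mathfrak g$ be the Lie algebra of the Zariski closure of $\rho_w(\Gamma)$, and let $\mathfrak s=\tau_d(\mathfrak{sl}(2,\C))$. The stabilizers of $\mathcal R$ and of its two neighbors show that $\mathfrak g$ contains $\mathfrak s$, and also its conjugate by $\exp(\pm w_ic_i)$ for $i=1,2$. Choose a non-zero $X_i\in\mathfrak s$ which anticommutes with $c_i$. For $w_i\ne0$, its conjugate is
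\[\cosh(2|w_i|)\,X_i\pm\frac{\sinh(2|w_i|)}{|w_i|}\,w_ic_iX_i.\]
So $w_ic_iX_i$ lies in $\mathfrak g\cap\mathfrak a$, where $\mathfrak a$ is the space of antilinear endomorphisms of $V$.

As a complex representation of the real Lie algebra $\mathfrak s$, the space $\mathfrak a\cong\C^d\otimes\overline{\C^d}$ is irreducible. Hence a non-zero proper real submodule $\mathfrak n$ satisfies $\mathfrak a=\mathfrak n\oplus\sqrt{-1}\,\mathfrak n$ and is maximal. Take $w_1=1$. For one of the choices $w_2=1$ and $w_2=\sqrt{-1}$, the elements $c_1X_1$ and $w_2c_2X_2$ then generate $\mathfrak a$. For that choice $\mathfrak g$ contains $\mathfrak a+[\mathfrak a,\mathfrak a]$. This is an ideal of $\mathfrak{sl}(V)$, because $\mathfrak a$ is the $(-1)$-eigenspace of conjugation by $\sqrt{-1}$. So $\mathfrak g=\mathfrak{sl}(V)$.
\end{proof}

\subsection{Whole components}

\begin{proof}[Proof of Corollary \ref{whole}]
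Let $F,H\subset\Gamma$ be the preimages of the icosahedral group and the triangle group. The group $F$ is finite. It is the binary icosahedral group, since the icosahedral group does not lift to $\SL(2,\C)$; in particular it is perfect. Under $\tau_4$ it acts irreducibly on $\R^8$, and its commutant is the algebra of quaternions. Let $\rho$ lie in the component of $\tau_4|_\Gamma$. By Corollary \ref{components}, it suffices to prove that $\rho$ is thick.

Since $F$ is finite, $\rho|_F$ is conjugate to $\tau_4|_F$. The same is true for $H$. To see this, let $U_j$ denote the $j$-dimensional irreducible representation of $\SL(2,\R)$. Then $\tau_4|_H=2U_4$, and $\mathfrak{gl}(8,\R)$ is a sum of copies of $U_1,U_3,U_5,U_7$. If $h_1,h_2,h_3$ are the standard generators of the triangle group, Weil's formula \cite{Weil} gives
\[\dim H^1(H,U_j)=\sum_i\operatorname{codim}U_j^{h_i}-2j+2\dim U_j^H.\]
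For $j=3,5,7$ the sums are $2+2+2$, $2+4+4$ and $4+4+6$, so all four cohomology groups vanish. The conjugacy class of $\tau_4|_H$ is therefore open \cite{Weil}. It is also closed, as the representation is semisimple.

The Zariski closure of $\rho(\Gamma)$ acts irreducibly, so it is reductive. Let $\mathfrak g$ be the derived algebra of its Lie algebra. It is normalized by $\rho(F)$, and it contains a copy $\mathfrak s_0$ of $\mathfrak{sl}(2,\R)$ acting as $2U_4$. The commutant $\mathcal Z$ of $\mathfrak g$ is a semisimple subalgebra of the commutant $M_2(\R)$ of $\mathfrak s_0$. Finite subgroups of $\mathsf{PGL}(2,\R)$ are solvable, so the perfect group $\rho(F)$ centralizes $\mathcal Z$. Thus $\mathcal Z$ embeds in the quaternions, and $\mathcal Z$ is $\R$ or $\C$.

We will use the following remark. The algebra $\mathfrak g$ cannot preserve a non-zero symmetric or Hermitian form which is unique up to a real scalar. Indeed, $\rho(F)$ would preserve that form, so it would be definite, whereas $\mathfrak s_0$ is non-compact.

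Suppose $\mathcal Z=\C$. Then $\mathfrak g+\sqrt{-1}\,\mathfrak g\subset\mathfrak{sl}(4,\C)$ is semisimple and contains an irreducibly acting $\mathfrak{sl}_2$. So it is $\mathfrak{sl}_2$, $\mathfrak{sp}_4$ or $\mathfrak{sl}_4$. If $\mathfrak g$ were a real form of it, then $\overline{\C^4}$ would be isomorphic, as a $\mathfrak g$-module, to $\C^4$ or to its dual. The first case contradicts $\mathcal Z=\C$, and the second contradicts the remark. So $\mathfrak g$ is complex, and contains a conjugate of $\tau_4(\mathfrak{sl}(2,\C))$.

Suppose $\mathcal Z=\R$, so that $\mathfrak g_\C$ acts irreducibly on $\C^8$. If $\mathfrak g_\C$ is not simple, it has an ideal $\mathfrak{sl}_2$ acting on the first factor of a decomposition $\C^8=\C^2\otimes\C^4$. The algebra $\mathfrak s_0$ projects trivially to any such ideal, since no tensor product with $U_2$ is isomorphic to $2U_4$. So the ideal is the traceless part of the commutant of $\mathfrak s_0$. In particular it is unique, and its real points form $\mathfrak{sl}(2,\R)$. Then $\rho(F)$ normalizes it and hence centralizes it, which is impossible.

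So $\mathfrak g_\C$ is simple, and it is one of $\mathfrak{sl}_2$, $\mathfrak{sl}_3$, $\mathfrak{so}_7$, $\mathfrak{so}_8$, $\mathfrak{sp}_8$, $\mathfrak{sl}_8$. The first is excluded because $\mathfrak s_0$ acts reducibly, and the next three by the remark. Hence $\mathfrak g$ is $\mathfrak{sp}(8,\R)$ or $\mathfrak{sl}(8,\R)$. Each contains a conjugate of $\tau_4(\mathfrak{sl}(2,\C))$. In all cases $\rho$ is thick by Lemma \ref{thick}.

For an example, take the Coxeter tetrahedron whose diagram is a cycle with labels $7,3,5,3$. Its Gram matrix has signature $(3,1)$. Two of its vertices are finite, of type $(2,3,5)$, and two are hyperideal, of type $(2,3,7)$. Truncating the latter gives a compact Coxeter polyhedron in $\Hb^3$ (see \cite{Vin}). The two new faces are disjoint and meet their neighbors at right angles.

In its reflection group, consider the subgroup of words of even length which involve the two new reflections an even number of times in total. Let $\Gamma$ be its preimage in $\SL(2,\C)$. Then $\Gamma$ satisfies the hypothesis of the corollary. The translates of the planes of the new faces are disjoint, form at least two orbits, and have stabilizers in $\Gamma$ which preserve their sides. By Section \ref{sec:bending}, the component contains Zariski dense representations.
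\end{proof}

\appendix
\section{Thickness of the irreducible representation}\label{app}

\begin{proof}[Proof of Lemma \ref{thick}]
Identify $V$ with the complex polynomials in $z$ of degree less than $d$. For $j\in\{1,2\}$, let $V_j$ be the subspace of those of degree less than $j$. Let $A\subset V$ be a real subspace of dimension $2j$. We claim that $V_j$ lies in the closure of the $\SL(2,\C)$-orbit of $A$.

It suffices to find $x\in\C$ at which no non-zero element of $A$ vanishes to order $j$. Indeed, after translating $x$ to $0$, the space $A$ is a graph over $V_j$, and real diagonal matrices contract this graph to $V_j$.

For $j=1$, let $u_1,u_2$ be a basis of $A$. The rational function $u_2/u_1$ is not a real constant, so it is non-real on a dense open set. Any $x$ in this set with $u_1(x)\ne0$ will do.

For $j=2$, the previous case shows that, for $x$ in a dense open set, the elements of $A$ vanishing at $x$ form a plane $A_x$. Suppose that every $x$ is a double zero of some non-zero $f_x\in A$. On a smaller open set we can choose $f_x$ to depend smoothly on $x$. Differentiating the identity $f_x(x)=0$ shows that both partial derivatives of $x\mapsto f_x$ lie in $A_x$, as does $f_x$ itself. So the map $x\mapsto[f_x]\in\Pb(A)$ has rank at most one, and it is constant on some arc. Then a non-zero polynomial vanishes on that arc, which is absurd. This proves the claim.

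Identify $V^*$ with $V$ by the real part of the invariant bilinear form. Suppose that no translate of $A$ is transverse to some subspace $B$ of codimension $2j$. Then every translate of $A$ pairs degenerately with every translate of $B^\perp$, and the same holds on the orbit closures. By the claim, $V_j$ then pairs degenerately with each of its own translates. But it pairs non-degenerately with its translate spanned by $z^{d-j},\dots,z^{d-1}$.
\end{proof}

\end{document}
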